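\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\SEP}{\mathsf{SEP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Asymptotically Optimal Stable Clustering of Normed Spaces}
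\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic primitive in metric algorithms is a random partition of a normed space into clusters of bounded diameter that rarely separates nearby points. The best possible trade-off between diameter and separation probability is called the separation modulus. Its order of growth is known for the classical spaces, but its leading constant has remained unknown, even for Euclidean space. We determine this constant for a broad class of symmetric norms and matrix norms. After normalization, the separation modulus is asymptotic to $4\sqrt{\lambda/\pi}$, where $\lambda$ is the first Dirichlet eigenvalue of the unit ball. This settles the problem for $\ell_p^n$ for every $2\le p\le\infty$. The answer is $2\sqrt{n/\pi}$ for $p=2$ and $2\sqrt{\pi n}$ for $p=\infty$. A separate argument gives $n/2$ for $p=1$. The upper bound for $p\ge 2$ comes from a race of exponential clocks. The lower bound rests on an isoperimetric inequality for many clusters, which allows arbitrary volumes, a non-Euclidean diameter constraint and an anisotropic surface energy.
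\end{abstract}

\noindent\textbf{Keywords:} Clustering, Random partitions, Separation modulus, Dirichlet eigenvalue, Isoperimetry

\section{Introduction}

We study how stable a clustering of a high-dimensional space can be. The clusters are required to have diameter at most $D$, and a perturbation of size $\delta$ should change the cluster of a point with probability at most $L\delta$. The infimum of $LD$ over all random partitions of a normed space $\bX$ is its \emph{separation modulus} $\SEP(\bX)$. Such partitions underlie the approximation of metrics by trees \citep{Bartal1996,Charikar1998}, the rounding of relaxations of labeling problems \citep{CKR2005}, and the extension of Lipschitz functions \citep{LeeNaor2005}.

\citet{Charikar1998} showed that $\SEP(\ell_p^n)$ has order $n^{1/p}$ for $1\le p\le2$, and \citet{Naor2024} showed that it has order $\sqrt n$ for $p\ge2$. To our knowledge, the leading constant has not been found for any $p$. For Euclidean space, the volumetric estimates of \citet{Naor2024} give
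\begin{equation}\label{eq:old}
\Big(\frac{\sqrt2}{e\sqrt\pi}-o(1)\Big)\sqrt n\;\le\;\SEP(\ell_2^n)\;\le\;\Big(\frac{2\sqrt2}{\sqrt\pi}+o(1)\Big)\sqrt n ,
\end{equation}
a gap of a factor $2e$. The standard constructions either shift a grid at random or carve out random translates of a convex body one after another. The available lower bounds do not tell us whether either construction is optimal.

In this paper we find the leading constant for a large family of spaces. Our contributions are the following.
\begin{itemize}
\item[(i)] We prove that $\SEP(\bX)=(4/\sqrt\pi+o(1))\sqrt{\lambda}$, where $\lambda$ is the first Dirichlet eigenvalue of the suitably normalized unit ball. The formula covers $\ell_p^n$ and the real Schatten classes for all $2\le p\le\infty$, among other norms. In particular,
\[
\SEP(\ell_2^n)=\Big(\frac2{\sqrt\pi}+o(1)\Big)\sqrt n,\qquad
\SEP(\ell_\infty^n)=\big(2\sqrt\pi+o(1)\big)\sqrt n .
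\]
Thus Euclidean ball carving is suboptimal by exactly a factor $\sqrt2$.
\item[(ii)] We derive the lower bound from a deterministic inequality for any finite family of disjoint sets of bounded diameter. The sets need not be convex or of equal volume.
\item[(iii)] We prove that $n/2\le\SEP(\ell_1^n)\le n/2+O(\sqrt{n\log n})$. Thus the randomly shifted grid is suboptimal by exactly a factor $2$.
\end{itemize}
We do not determine the constant for $1<p<2$. In that range we obtain explicit bounds that do not match.

Several lines of research are close to ours. The first concerns random partitions and foams. \citet{Naor2024} connects the separation modulus with the Cheeger constant and the Dirichlet eigenvalue of the unit ball, up to universal constants. Squared ground states were used to build periodic tilings of small surface area by \citet{KORW2008} and \citet{AlonKlartag2009}. Assigning points to centers by exponential clocks is also a known rule \citep{BNS2013,MPX2013,MoultonJiang2018}. Our upper bound combines these two devices.

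The second line concerns isoperimetry for many cells. \citet{MilmanNeeman2022} solved the Gaussian multi-bubble problem. \citet{NovagaSong2026} apply their theorem under a Gaussian weight, and average over the center of the weight, to bound the Euclidean perimeter of high-dimensional tiles of given volume. This is the work closest to ours, and we use the same localization. In Euclidean space, where the isodiametric and isoperimetric problems have the same solution, their method is a natural alternative route to our lower bound. For other norms, a volume constraint does not capture the diameter constraint, and the relevant surface energy is not the Euclidean perimeter. We therefore replace the multi-bubble theorem by a paired calibration in the sense of \citet{LawlorMorgan1994}, which we construct from the clusters themselves.

Section~\ref{sec:prelim} fixes notation and lists the standard facts that we need. Section~\ref{sec:form} reduces lower bounds on $\SEP$ to a variational problem. Section~\ref{sec:prop} states the main results, and Section~\ref{sec:alg} describes the optimal partition. Section~\ref{sec:disc} discusses what remains open. The proofs are in the Appendix.

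\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $\bX=(\R^n,\|\cdot\|)$ is a normed space with closed unit ball $B$, and diameters refer to $\|\cdot\|$. The Euclidean norm is $|\cdot|$. We write $Z$ for a standard Gaussian vector in $\R^n$, $\gamma$ for its law and $\phi$ for its density. The letters $c$ and $C$ denote positive universal constants, and $u_\pm=\max\{\pm u,0\}$. For a convex body $K$ we set
\[
\lambda(K)=\inf\Big\{\int|\nabla\psi|^2:\ \psi\in H_0^1(\operatorname{int}K),\ \int\psi^2=1\Big\},\qquad \lambda=\lambda(B).
\]
The nonnegative minimizer is unique and is called the \emph{ground state}.

\begin{definition}
A \emph{random partition} is a random labeling $\cP:\R^n\to\mathbb N$ that is jointly measurable in the point and the randomness. Its \emph{clusters} are its level sets. It is \emph{$D$-bounded} if all clusters have diameter at most $D$ almost surely. It has \emph{rate} $L$ if
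\[
\Pb\big(\cP(x)\ne\cP(y)\big)\le L\|x-y\|\qquad\text{for all }x,y\in\R^n .
\]
We let $\SEP(\bX)$ be the infimum of $LD$ over all such partitions.
\end{definition}

By dilation, the infimum is the same for each fixed $D$, and it is unchanged when the norm is multiplied by a constant.

\subsection{Basic Geometric and Probabilistic Facts}

For a set $E$ of finite perimeter, $\partial^*E$ is its reduced boundary and $\nu_E$ is its inner unit normal. Integrals over boundaries are taken with respect to $(n-1)$-dimensional Hausdorff measure. We use the following published results.

\begin{itemize}
\item[(F1)] The derivative of $1_E$ in direction $v$ has total variation $\int_{\partial^*E}|\ip{v}{\nu_E}|$, and the Gauss--Green formula holds on $E$. If finitely many sets of finite perimeter partition $\R^n$, then almost every point of the union of their reduced boundaries belongs to exactly two of them, and the two normals are opposite \citep[Chapter~3 and Theorem~4.17]{AFP2000}.
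\item[(F2)] For convex bodies, $\lambda\big(\frac12(K+K')\big)\le\frac12\big(\lambda(K)+\lambda(K')\big)$ \citep{BrascampLieb1976}.
\item[(F3)] If $\gamma(F)=p\le1/2$, then $\int_{\partial^*F}\phi\ge c\,p\sqrt{\log(1/p)}$. This is a weak form of the Gaussian isoperimetric inequality \citep{Borell1975}.
\item[(F4)] For independent uniform signs $\sigma_i$ and $a\in\R^n$,
\[
\Big|\,\E\big|\textstyle\sum_i a_i\sigma_i\big|-\sqrt{2/\pi}\,|a|\,\Big|\le C\|a\|_\infty .
\]
This follows from the Berry--Esseen theorem in $L^1$ \citep{Goldstein2010}.
\item[(F5)] If $O$ is a Haar distributed orthogonal $d\times d$ matrix and $A$ has Frobenius norm $1$, then $\sqrt d\,\tr(AO)$ is within $C/d$ of a standard Gaussian in total variation \citep{Meckes2008}. Its second moment is $1$, so $\E|\sqrt d\,\tr(AO)|=\sqrt{2/\pi}+o(1)$ uniformly in $A$.
\end{itemize}

\section{A Variational Formulation of Stable Clustering}\label{sec:form}

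A partition of small rate must have little boundary in every direction of the unit ball. To make this precise, let $\xi$ be a random vector in $B$ that is not concentrated on a proper subspace, and put
\[
\omega(\nu)=\E|\ip{\xi}{\nu}|.
\]
A \emph{cluster family} $\cE=(E_1,\dots,E_N)$ consists of finitely many disjoint bounded sets of positive volume and finite perimeter. We let $E_0$ be the complement of their union and set $\Sigma_{ab}=\partial^*E_a\cap\partial^*E_b$. The volume and the cost of the family are
\[
\vol(\cE)=\sum_{a=1}^N\vol(E_a),\qquad
\Cost(\cE)=\sum_{0\le a<b\le N}\int_{\Sigma_{ab}}\omega(\nu_{E_a})=\frac12\sum_{a=0}^N\int_{\partial^*E_a}\omega(\nu_{E_a}).
\]

\begin{proposition}\label{prop:reduction}
Suppose that $\bX$ has a $D$-bounded random partition of rate $L$. Then for every $\varepsilon>0$ there is a cluster family $\cE$ whose sets have diameter at most $D$ and for which $\Cost(\cE)\le(L+\varepsilon)\vol(\cE)$.
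\end{proposition}

\begin{remark}\label{rem:pair}
To bound the cost from below, we attach a vector field $U_a$ of length at most $1$ to each set. The total flux then involves only the differences $U_a-U_b$ on the interfaces. Treating the sets one at a time amounts to the estimate $|U_a-U_b|\le2$. We construct fields that are almost nonnegatively correlated at every point, so that $|U_a-U_b|\le\sqrt2+o(1)$. This gain of $\sqrt2$ makes the bound sharp.
\end{remark}

\section{Properties}\label{sec:prop}

We first state an isoperimetric inequality for cluster families and then turn to separation moduli. Both results concern norms that have many symmetries and whose unit ball extends farthest in its most spread-out directions.

\begin{assumption}\label{as:norm}
The norm satisfies $|x|\le\sqrt n\,\|x\|$ for all $x$, and it is of one of three types.
\begin{itemize}
\item[(E)] $\|x\|=|x|/\sqrt n$. In this case $\xi$ is uniform on the Euclidean sphere of radius $\sqrt n$.
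\item[(S)] The norm is invariant under permutations and sign changes of the coordinates, $\|(1,\dots,1)\|=1$, and $\|e_1\|\ge n^{-1/2}\log^2n$. In this case $\xi$ is uniform on $\{-1,1\}^n$.
\item[(M)] $\R^n$ is the space of real $d\times d$ matrices, $\|OAO'\|=\|A\|$ for all orthogonal $O,O'$, and $\|\sqrt d\,I\|=1$. In this case $\xi=\sqrt d\,O$ with $O$ Haar distributed.
\end{itemize}
\end{assumption}

In each case $\|\xi\|=1$ and $|\xi|=\sqrt n$. For fixed $2<p\le\infty$ and large $n$, the norm $n^{-1/p}\|x\|_p$ has type (S). The Schatten $p$-norms with $2\le p\le\infty$ have type (M) after normalization. In the two theorems below, the $o(1)$ terms tend to zero as $n\to\infty$, uniformly over all norms satisfying Assumption~\ref{as:norm} and all cluster families.

\subsection{Isoperimetric Properties}

\begin{theorem}\label{thm:iso}
Suppose that Assumption~\ref{as:norm} holds. Every cluster family $\cE$ whose sets have diameter at most $2$ satisfies
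\[
\Cost(\cE)\;\ge\;\Big(\frac{2}{\sqrt\pi}-o(1)\Big)\sqrt\lambda\,\vol(\cE).
\]
\end{theorem}

In case (S) the energy is anisotropic. It equals about $\sqrt{2/\pi}$ at a unit normal with small coordinates, but only $1/\sqrt2$ at $(e_1+e_2)/\sqrt2$. Theorem~\ref{thm:iso} shows that a partition cannot profit from these cheaper normals to leading order.

\subsection{Separation Properties}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{as:norm} holds. Then
\[
\SEP(\bX)=\Big(\frac{4}{\sqrt\pi}+o(1)\Big)\sqrt{\lambda}.
\]
\end{theorem}

For $\ell_p^n$, the eigenvalue reduces to a one-dimensional quantity. Put $\mu_\infty=\pi^2/4$, and for $p<\infty$ define
\[
\mu_p=\inf\Big\{\int_\R(\psi')^2:\ \psi\in C_c^1(\R),\ \int_\R\psi^2=1,\ \int_\R|x|^p\psi^2\le1\Big\}.
\]
The uncertainty principle gives $\mu_2=1/4$.

\begin{corollary}\label{cor:lp}
For every fixed $2\le p\le\infty$,
\[
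\lim_{n\to\infty}\frac{\SEP(\ell_p^n)}{\sqrt n}=4\sqrt{\frac{\mu_p}{\pi}}.
\]
The limit is $2/\sqrt\pi$ for $p=2$ and $2\sqrt\pi$ for $p=\infty$.
\end{corollary}

\begin{remark}
Corollary~\ref{cor:lp} raises the lower bound in \eqref{eq:old} by a factor $\sqrt2\,e$ and lowers the upper bound by a factor $\sqrt2$.
\end{remark}

When $p<2$, the longest vectors in the unit ball are the coordinate vectors, and Assumption~\ref{as:norm} fails. A different argument settles the case $p=1$.

\begin{proposition}\label{prop:small}
For every fixed $1\le p<2$,
\[
\Big(\frac{n}{p+1}\Big)^{1/p}\le\SEP(\ell_p^n)\le\Big(\frac{2}{\sqrt\pi}\big(\E|Z_1|^p\big)^{1/p}+o(1)\Big)n^{1/p}.
\]
For $p=1$ the lower bound is asymptotically attained: $\SEP(\ell_1^n)\le n/2+O(\sqrt{n\log n})$.
\end{proposition}

\section{Partitioning Algorithm}\label{sec:alg}

\subsection{A Race of Exponential Clocks}

Let $f$ be a Lipschitz probability density on $\R^n$ with compact support. The partition is built in two steps.

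\medskip
\noindent\textbf{Step 1:} Sample a Poisson process $\{(c_j,T_j)\}$ of unit intensity on $\R^n\times(0,\infty)$.

\smallskip
\noindent\textbf{Step 2:} Give $x$ the label $j$ that minimizes $T_j/f(x-c_j)$, and break ties by the index.

\medskip
Almost surely the minimum is finite and attained for every $x$. Indeed, the centers are dense, and only finitely many of the ratios lie below any given level. The $j$th cluster is contained in $c_j+\operatorname{supp}f$. The rate is controlled by the seminorm
\[
\Gamma_f(v)=\frac12\iint\big|f(u)\,\partial_vf(u')-f(u')\,\partial_vf(u)\big|\,du\,du'=\frac12\,\E\big|\ip{v}{S-S'}\big|,
\]
where $S$ and $S'$ are independent copies of the score $\nabla\log f(Y)$, with $Y$ distributed according to $f$.

\begin{proposition}\label{prop:clock}
The partition above satisfies $\Pb(\cP(x)\ne\cP(y))\le\Gamma_f(y-x)$ for all $x,y$.
\end{proposition}

Bounding the two scores separately gives $\Gamma_f(v)\le\E|\ip{v}{S}|$. When $\ip{v}{S}$ is nearly Gaussian, independence improves this by $\sqrt2$, which is the factor that appeared in Remark~\ref{rem:pair}.

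\subsection{Choosing the Kernel}\label{sec:kernel}

Let $\psi$ be the ground state of $B$. The density $\psi^2$ has Fisher information $4\lambda$, the least possible on $B$. Its score is singular at the boundary, so we smooth it and then truncate. Put $t=\log^{-2}n$ and $\eta=\log^{-1/4}n$. Let $g$ be the density of $X+\sqrt t\,Z$, where $X$ has density $\psi^2$ and is independent of $Z$. Define
\begin{equation}\label{eq:kernel}
\chi(x)=\min\Big\{1,\Big(2-\frac{\|x\|-1}{\eta}\Big)_+\Big\},\qquad \alpha=\int g\chi,\qquad f=\frac{g\chi}{\alpha}.
\end{equation}
Appendix~\ref{app:alg} shows that this kernel attains the value in Theorem~\ref{thm:main}.

\section{Discussion}\label{sec:disc}

For the norms in Assumption~\ref{as:norm}, a single eigenvalue determines the separation modulus to leading order, and a race of exponential clocks is asymptotically optimal among all random partitions.

Several questions remain. First, the constant for $1<p<2$ is still unknown. The normalized constants at the endpoints are $1/2$ and $2/\sqrt\pi$, and they are attained by different constructions. Second, our lower bound selects a scale by a pigeonhole argument and does not identify the second-order term. Finally, a finite point set can be easier to cluster than the whole space. It would be useful to know the sharp constant as a function of the number of points.

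\appendix

\section*{Summary of Appendix}

Appendix~\ref{app:red} proves the reduction to cluster families. Appendix~\ref{app:iso} proves the isoperimetric inequality, starting with four auxiliary lemmas. Appendix~\ref{app:alg} analyzes the algorithm and completes the proof of Theorem~\ref{thm:main}. Appendix~\ref{app:lp} treats the spaces $\ell_p^n$.

\section{Proof of Proposition~\ref{prop:reduction}}\label{app:red}

Let $Q$ be a cube of side $\ell>1$. Let $\cP'$ agree with $\cP$ on $Q$ and take a new label $0$ outside $Q$. For $h>0$ define
\[
J_h=h^{-1}\,\E_\xi\vol\{x:\cP'(x)\ne\cP'(x+h\xi)\}.
\]
Since $\|\xi\|\le1$, the expectation of $J_h$ over the partition is at most $\bar J=L\ell^n+C_\xi\ell^{n-1}$, where $C_\xi$ depends on neither $h$ nor $\ell$. By Fatou's lemma, some $D$-bounded realization satisfies $\liminf_kJ_{1/k}\le\bar J$.

Fix this realization. Keep finitely many of its clusters $E_1,\dots,E_N\subset Q$, each of positive volume, with total volume at least $\ell^n-1$. Give all other points the label $0$, and call their union $E_0$. Merging labels does not increase $J_h$, and now
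\[
J_h=\frac1{2h}\sum_{a=0}^N\E_\xi\vol\big(E_a\triangle(E_a-h\xi)\big).
\]
Difference quotients converge to directional derivatives in the sense of distributions. Lower semicontinuity of total variation and Fatou's lemma therefore give
\[
\frac12\sum_{a=0}^N\E_\xi\,|\partial_\xi1_{E_a}|(\R^n)\le\bar J.
\]
The directions in which all these variations are finite span $\R^n$, so each $E_a$ has finite perimeter. By (F1), the left side equals $\Cost(\cE)$. Since $\vol(\cE)\ge\ell^n-1$, it suffices to take $\ell$ large.\hfill$\blacksquare$

\section{Proof of Theorem~\ref{thm:iso}}\label{app:iso}

Assumption~\ref{as:norm} is in force throughout this appendix, and $n$ is large.

\subsection{Auxiliary Lemmas}

We begin with elementary consequences of the normalization.

\begin{lemma}\label{lem:basic}
We have $\|x\|\le|x|$ for all $x$ and $\lambda\ge n/4$. Both $\E\|Z\|$ and $\E\|Z\|_\infty$ are at most $3\sqrt{\log n}$.
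\end{lemma}

\begin{proof}
In case (S) the ball $B$ contains the cube, so $\|x\|\le\|x\|_\infty$. In case (M) every contraction is an average of orthogonal matrices, so $\|A\|\le\|A\|_{\rm op}/\sqrt d$. The bounds on the norm follow from $\E\|Z\|_\infty\le\sqrt{2\log(2n)}$ and $\E\|Z\|_{\rm op}\le2\sqrt d$. Case (E) is immediate. Finally, $|x|\le\sqrt n$ on $B$, so the ground state satisfies
\[
n=-2\int\psi\ip{x}{\nabla\psi}\le2\sqrt{n\lambda}.\qedhere
\]
\end{proof}

The next lemma shows that $\omega$ behaves like a multiple of the Euclidean norm when it is tested against a vector with small coordinates. The normal $\nu$ is arbitrary.

\begin{lemma}\label{lem:omega}
For every $\nu$ we have $\omega(\nu)\ge|\nu|/2$. Moreover, there is a sequence $\theta_n\to0$ such that
\[
\ip{w}{\nu}\le\big(\sqrt{\pi/2}\,|w|+\theta_n\big)\,\omega(\nu)
\]
whenever $|w|\le2$ and $\|w\|_\infty\le\kappa:=4n^{-1/4}\log n$.
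\end{lemma}

\begin{proof}
In cases (E) and (M) we have $\omega(\nu)=(\sqrt{2/\pi}+o(1))|\nu|$ uniformly in $\nu$, by rotation invariance and by (F5) respectively. Both claims follow.

In case (S) the first claim is Khintchine's inequality. For the second, we may assume $\nu_1\ge\dots\ge\nu_n\ge0$. Put $k=\lceil1/\kappa\rceil$, and obtain $\nu'$ from $\nu$ by replacing the first $k$ coordinates with their average. Since $\omega$ is convex and permutation invariant, $\omega(\nu')\le\omega(\nu)$. Also $\|\nu'\|_\infty\le|\nu'|/\sqrt k$, so (F4) gives
\[
\omega(\nu)\ge\big(\sqrt{2/\pi}-C/\sqrt k\big)|\nu'|.
\]
Splitting the inner product after the $k$th coordinate gives
\[
\ip{w}{\nu}\le\kappa k\,\nu_1'+|w||\nu'|\le\big(\kappa\sqrt k+|w|\big)|\nu'|.
\]
The claim follows because $k\to\infty$ and $\kappa\sqrt k\to0$.
\end{proof}

We now construct the calibration. For a cluster family $(F_1,\dots,F_N)$, define the Gaussian masses, centroids and \emph{deficits}
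\begin{equation}\label{eq:pmd}
p_a=\gamma(F_a),\qquad m_a=\frac1{p_a}\int_{F_a}z\,d\gamma,\qquad \Delta_a=\log\frac1{p_a}-\frac{|m_a|^2}2 .
\end{equation}
By Jensen's inequality, $1\ge\int_{F_a}e^{\ip{m_a}{z}-|m_a|^2/2}\,d\gamma\ge p_ae^{|m_a|^2/2}$. Hence $\Delta_a\ge0$.

\begin{lemma}\label{lem:calib}
Fix $0<\varepsilon<1/10$ and $K\ge1$, and let $\Lambda$ be sufficiently large in terms of $\varepsilon$ and $K$. Suppose that every index $a$ in a set $\cG\subset\{1,\dots,N\}$ satisfies
\begin{equation}\label{eq:good}
\Lambda\le|m_a|^2\le2K\Lambda,\qquad\Delta_a\le\varepsilon^2\Lambda,\qquad\|m_a\|_\infty\le\frac\kappa2\,|m_a|.
\end{equation}
Then
\[
\big(\sqrt{\pi(1+2\varepsilon)}+\theta_n\big)\sum_{0\le a<b\le N}\int_{\partial^*F_a\cap\partial^*F_b}\omega(\nu_{F_a})\,\phi\;\ge\;(1-3\varepsilon)\sqrt\Lambda\sum_{a\in\cG}p_a .
\]
\end{lemma}

\begin{proof}
We may assume that $\cG$ is nonempty. Put $q=\sum_{a\in\cG}p_a\le1$ and $T=\varepsilon\Lambda$. For $a\in\cG$ define
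\[
\delta_a(z)=\log\frac1{p_a}+\frac{|m_a|^2}2-\ip{m_a}{z},\qquad
W(z)=\log\sum_{a,b\in\cG}e^{-\delta_a(z)-\delta_b(z)-\ip{m_a}{m_b}}.
\]
The mean of $\delta_a$ over $F_a$ is $\Delta_a$. The $(a,b)$ term in the sum defining $W$ equals
\[
p_ap_b\exp\Big(\ip{m_a+m_b}{z}-\tfrac12|m_a+m_b|^2\Big).
\]
Consequently,
\begin{equation}\label{eq:means}
\int e^{-\delta_a}\,d\gamma=p_a,\qquad\int e^W\,d\gamma=q^2\le q.
\end{equation}
Define the Lipschitz vector fields
\[
U_a=\chi_a\,\frac{m_a}{|m_a|},\qquad\chi_a=\Big(1-\frac{(\delta_a)_++W_+}{T}\Big)_+\qquad(a\in\cG),
\]
and put $U_a=0$ for every other index, including $a=0$.

\smallskip
\noindent\textbf{Bound on the differences.} Suppose that $\chi_a(z)>0$ and $\chi_b(z)>0$. By the definition of $W$,
\[
-\ip{m_a}{m_b}\le\delta_a(z)+\delta_b(z)+W(z)\le2T .
\]
Since $|m_a||m_b|\ge\Lambda$, it follows that $\ip{U_a}{U_b}\ge-2\varepsilon$ at every point and for every pair of indices. Therefore
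\begin{equation}\label{eq:diff}
|U_a-U_b|^2\le2+4\varepsilon,\qquad\|U_a-U_b\|_\infty\le\kappa .
\end{equation}

\smallskip
\noindent\textbf{Bound on the flux.} We have $(\delta_a)_+\le\delta_a+e^{-\delta_a}$ and $W_+\le e^W$. The sets $F_a$ are disjoint, so \eqref{eq:good} and \eqref{eq:means} give
\[
\sum_{a\in\cG}\int_{F_a}\chi_a\,d\gamma\;\ge\;q-\frac{\varepsilon^2\Lambda q+2q}{T}\;=\;\Big(1-\varepsilon-\frac2T\Big)q .
\]
Wherever $\chi_a>0$,
\[
\ip{m_a}{z}=|m_a|^2+\Delta_a-\delta_a(z)\ge|m_a|^2-T\ge(1-\varepsilon)|m_a|^2 .
\]
The gradient of $W$ is a convex combination of the vectors $m_a+m_b$. Thus $|\nabla\chi_a|\le3\sqrt{2K\Lambda}/T$ almost everywhere. Combining these three estimates, we obtain
\begin{align*}
\sum_{a\in\cG}\int_{F_a}\big(\ip{z}{U_a}-\dv U_a\big)\,d\gamma
&\ge\Big[(1-\varepsilon)\Big(1-\varepsilon-\frac2T\Big)\sqrt\Lambda-\frac{3\sqrt{2K}}{\varepsilon\sqrt\Lambda}\Big]q\\
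&\ge(1-3\varepsilon)\sqrt\Lambda\,q
\end{align*}
for large $\Lambda$. By (F1), the left side equals
\[
\sum_{0\le a<b\le N}\int_{\partial^*F_a\cap\partial^*F_b}\ip{U_a-U_b}{\nu_{F_a}}\,\phi .
\]
We conclude by applying Lemma~\ref{lem:omega} and \eqref{eq:diff} to the integrand.
\end{proof}

The last lemma finds a scale at which most clusters satisfy \eqref{eq:good}. Let $\cE$ be a cluster family of volume $V$. For $t>0$ and $y\in\R^n$, consider the rescaled sets $F_a=(E_a-y)/\sqrt t$. Write $p_a(t,y)$, $m_a(t,y)$ and $\Delta_a(t,y)$ for their quantities \eqref{eq:pmd}. Then
\begin{equation}\label{eq:heat}
\partial_tp_a=\tfrac12\dv\nabla p_a,\qquad m_a=\sqrt t\,\nabla\log p_a,\qquad\int p_a\,dy=\vol(E_a).
\end{equation}
Let $X$ be uniform on $E_1\cup\dots\cup E_N$ and independent of $Z$. Let $A$ be the label of $X$, and put $Y=X-\sqrt t\,Z$. The pair $(A,Y)$ has density $p_a(t,y)/V$. We set
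\[
H=\log\frac1{p_A(t,Y)},\qquad M=m_A(t,Y)=\E[Z\mid A,Y],\qquad\Delta=H-\frac{|M|^2}{2}\ge0 .
\]

\begin{lemma}\label{lem:scale}
For each $0<\varepsilon<1/10$ there are $K\ge1$ and $n_0$ with the following property. Suppose that $n\ge n_0$, that the sets of $\cE$ have diameter at most $2$, and that $\Cost(\cE)\le2\sqrt\lambda\,V$. Then there is $t\in[n^{-1/2},n^{-1/4}]$ such that, with probability at least $1-4\varepsilon$,
\begin{equation}\label{eq:event}
2(1-\varepsilon)\lambda t\le H\le K\lambda t,\qquad\Delta\le\varepsilon^2\lambda t,\qquad\|M\|_\infty\le\log n .
\end{equation}
\end{lemma}

\begin{proof}
In this range of $t$ we have $\lambda t\ge\sqrt n/4$. We bound four failure probabilities by $\varepsilon$ each. Only the third bound requires a special choice of $t$. The functions $p_a$ are smooth and positive with Gaussian tails, so integration by parts gives, for fixed $s>0$,
\begin{equation}\label{eq:dissip}
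\frac{d}{dt}\int p_a^{1+s}\,dy=-\frac{s(1+s)}2\int p_a^{1+s}\,|\nabla\log p_a|^2\,dy=-\frac{2s}{1+s}\int\big|\nabla p_a^{(1+s)/2}\big|^2\,dy .
\end{equation}

\smallskip
\noindent\textbf{Lower bound on $H$.} Fix $a\ge1$. Let $K_a$ be the closed convex hull of $E_a$, and put $\eta=n^{-1/16}$ and $\Omega=K_a+2\eta B$. The diameter bound gives $\frac12(\Omega-\Omega)\subset(1+2\eta)B$. By (F2),
\[
\lambda(\Omega)\ge(1+2\eta)^{-2}\lambda .
\]
Since $\|\cdot\|\le|\cdot|$, there is a cutoff $\zeta:\R^n\to[0,1]$ that equals $1$ on $K_a+\eta B$, vanishes outside $\Omega$, and satisfies $|\nabla\zeta|\le1/\eta$. For $0<u\le t$, Markov's inequality and Lemma~\ref{lem:basic} give
\[
\int_{\{\zeta<1\}}p_a(u,y)\,dy\le\vol(E_a)\,\Pb\big(\sqrt u\,\|Z\|>\eta\big)\le\tau\vol(E_a),\qquad\tau=3n^{-1/16}\sqrt{\log n}.
\]

Now fix $t$, put $s=\varepsilon^{-2}/(\lambda t)$, and let $w_u=p_a(u,\cdot)^{(1+s)/2}$. The function $I(u)=\int w_u^2$ is nonincreasing and at most $\vol(E_a)$. Suppose that $I(t)\ge\sqrt\tau\vol(E_a)$. Since $w_u^2\le p_a(u,\cdot)$, we then have $\int\zeta^2w_u^2\ge(1-\sqrt\tau)I(u)$ for all $u\le t$. It follows that
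\[
\|\nabla w_u\|_{L^2}\ge\sqrt{\lambda(\Omega)}\,\|\zeta w_u\|_{L^2}-\eta^{-1}\|w_u\|_{L^2}\ge(1-o(1))\sqrt{\lambda I(u)}.
\]
By \eqref{eq:dissip}, $I'\le-(2-o(1))s\lambda I$ on $(0,t]$. Hence, whether or not $I(t)\ge\sqrt\tau\vol(E_a)$,
\[
I(t)\le\big(e^{-2/\varepsilon^2}+o(1)\big)\vol(E_a).
\]
Summing over $a$ gives $\E e^{-sH}\le e^{-2/\varepsilon^2}+o(1)$. By Markov's inequality,
\[
\Pb\big(H<2(1-\varepsilon)\lambda t\big)\le e^{-2/\varepsilon}+o(1)\le\varepsilon .
\]

\smallskip
\noindent\textbf{Upper bound on $H$.} A change of variables gives
\begin{equation}\label{eq:average}
\int_{\R^n}\Big(\int_{\partial^*F_a}\omega(\nu_{F_a})\,\phi\Big)dy=\sqrt t\int_{\partial^*E_a}\omega(\nu_{E_a})\qquad(0\le a\le N).
\end{equation}
Apply (F3) to $F_1,\dots,F_N$, use $\omega(\nu)\ge|\nu|/2$, and integrate over $y$. This yields
\[
\E\sqrt H\le\sqrt{\log2}+C\sqrt t\,\Cost(\cE)/V\le C'\sqrt{\lambda t}
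\]
with a universal constant $C'\ge1$. Thus $\Pb(H>K\lambda t)\le\varepsilon$ for $K=(C'/\varepsilon)^2$.

\smallskip
\noindent\textbf{Bound on $\Delta$.} We now let the exponent vary with time, as in the hypercontractivity argument of \citet{Gross1975}. Put $s=s(t)=1/(\lambda t)$ and
\[
\Psi(t)=\E e^{-sH}=\frac1V\sum_{a=1}^N\int p_a^{1+s}\,dy\in[0,1].
\]
From \eqref{eq:heat}, \eqref{eq:dissip} and $s'=-s/t$ we get
\[
t\Psi'(t)=\E\Big[e^{-sH}\Big(sH-\frac{s(1+s)}2|M|^2\Big)\Big]\ge\E\big[s\Delta\,e^{-sH}\big]-s .
\]
The last step uses $\frac s2|M|^2e^{-sH}\le sHe^{-sH}\le1$. The interval $[n^{-1/2},n^{-1/4}]$ has measure $\frac14\log n$ with respect to $dt/t$, so it contains a point with $t\Psi'(t)\le4/\log n$. At this point,
\[
\Pb\big(\Delta>\varepsilon^2\lambda t,\ H\le K\lambda t\big)\le\frac{e^K}{\varepsilon^2}\Big(\frac4{\log n}+\frac4{\sqrt n}\Big)\le\varepsilon .
\]

\smallskip
\noindent\textbf{Bound on $M$.} By Jensen's inequality, $\E\|M\|_\infty\le\E\|Z\|_\infty\le3\sqrt{\log n}$. Hence $\Pb(\|M\|_\infty>\log n)\le\varepsilon$ for large $n$.
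\end{proof}

\subsection{Proof of the Isoperimetric Inequality}

Fix $0<\varepsilon<1/10$ and write $V=\vol(\cE)$. If $\Cost(\cE)>2\sqrt\lambda\,V$, there is nothing to prove. Otherwise take $K$ and $t$ from Lemma~\ref{lem:scale}, and put
\[
\Lambda=4(1-2\varepsilon)\lambda t\;\ge\;\lambda t\;\ge\;\sqrt n/4 .
\]
For each $y$, let $\cG(y)$ be the set of labels $a$ for which \eqref{eq:event} holds at $(A,Y)=(a,y)$. For these labels, the identity $|M|^2=2H-2\Delta$ gives $\Lambda\le|m_a|^2\le2K\Lambda$. We also have $\Delta_a\le\varepsilon^2\Lambda$ and $\|m_a\|_\infty\le\log n\le\frac\kappa2|m_a|$. So \eqref{eq:good} holds. By Lemma~\ref{lem:scale},
\[
\int\sum_{a\in\cG(y)}p_a(t,y)\,dy\ge(1-4\varepsilon)V .
\]
Apply Lemma~\ref{lem:calib} for each $y$, and integrate using \eqref{eq:average}. We obtain
\[
\big(\sqrt{\pi(1+2\varepsilon)}+\theta_n\big)\sqrt t\,\Cost(\cE)\ge2(1-3\varepsilon)(1-4\varepsilon)\sqrt{(1-2\varepsilon)\lambda t}\;V .
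\]
The threshold on $n$ depends only on $\varepsilon$. Cancel $\sqrt t$, let $n\to\infty$, and then let $\varepsilon\to0$. This proves Theorem~\ref{thm:iso}.\hfill$\blacksquare$

\section{Analysis of the Partitioning Algorithm}\label{app:alg}

\subsection{Proof of Proposition~\ref{prop:clock}}

Put $p(c)=f(x-c)$, $q(c)=f(y-c)$ and
\[
R(c)=\int\big|p(c')q(c)-q(c')p(c)\big|\,dc'.
\]
A Poisson point $(c,T)$ with $p(c)q(c)>0$ wins at both $x$ and $y$ when no other point $(c',T')$ satisfies
\[
T'<T\max\{p(c')/p(c),\,q(c')/q(c)\}.
\]
Ties have probability zero. The excluded region has measure $T(p+q+R)/(2pq)$, evaluated at $c$. Mecke's formula therefore gives
\[
\Pb\big(\cP(x)=\cP(y)\big)=\int_{\{pq>0\}}\frac{2pq}{p+q+R}\,dc ,
\]
which is a form of the collision formula of \citet{MoultonJiang2018}.

Since $R\ge|p-q|$, we have $4pq\ge(p+q)^2-R^2$. The integrand is thus at least $(p+q-R)/2$, and this last expression vanishes where $pq=0$. It follows that
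\[
\Pb\big(\cP(x)\ne\cP(y)\big)\le\frac12\int R(c)\,dc .
\]
The right side depends only on $y-x$. For $y-x=hv$ it equals $h\Gamma_f(v)+o(h)$, because the difference quotients of $f$ converge in $L^1$. To finish, divide the segment $[x,y]$ into $k$ equal parts, apply the union bound, and let $k\to\infty$.\hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bound follows from Proposition~\ref{prop:reduction} with $D=2$ and Theorem~\ref{thm:iso}.

For the upper bound we use the kernel \eqref{eq:kernel}. It is supported on $(1+2\eta)B$, so the partition is $(2+4\eta)$-bounded. By Lemma~\ref{lem:basic},
\[
\alpha\ge1-\Pb\big(\sqrt t\,\|Z\|>\eta\big)\ge1-3\log^{-1/4}n .
\]
Fix $v$ with $\|v\|\le1$, so that $|v|\le\sqrt n$. The product rule gives
\begin{equation}\label{eq:cut}
\Gamma_f(v)\le\alpha^{-2}\big(\Gamma_g(v)+\|\partial_v\chi\|_{L^\infty}\big).
\end{equation}
Here $\|\partial_v\chi\|_{L^\infty}\le1/\eta=o(\sqrt\lambda)$. By Proposition~\ref{prop:clock}, it remains to prove that
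\begin{equation}\label{eq:goal}
\Gamma_g(v)\le\Big(\frac2{\sqrt\pi}+o(1)\Big)\sqrt\lambda .
\end{equation}

Let $Y=X+\sqrt t\,Z$ be as in Section~\ref{sec:kernel}. Its score has the two representations
\[
S=\E\Big[\frac{2\nabla\psi(X)}{\psi(X)}\,\Big|\,Y\Big]=-\frac{\E[Z\mid Y]}{\sqrt t}.
\]
The first gives $\E|S|^2\le4\lambda$, and the second gives $\E\|S\|_\infty\le3\log^{3/2}n$. Put $G=S-S'$, so that $\E|G|^2\le8\lambda$. The ground state is unique, so the law of $G$ is invariant under all orthogonal symmetries of $B$. We claim that
\begin{equation}\label{eq:clt}
\E|\ip{v}{G}|\le\big(\sqrt{2/\pi}+o(1)\big)\sqrt{8\lambda}.
\end{equation}

\smallskip
\noindent\textbf{Case (E).} By rotation invariance, the left side is $(\sqrt{2/\pi}+o(1))\,|v|\,\E|G|/\sqrt n$.

\smallskip
\noindent\textbf{Case (S).} We may multiply the coordinates of $G$ by independent signs, and each coordinate satisfies $\E G_i^2\le8\lambda/n$. By (F4) and Jensen's inequality,
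\[
\E|\ip{v}{G}|\le\sqrt{2/\pi}\,|v|\sqrt{8\lambda/n}+C\|v\|_\infty\,\E\|G\|_\infty .
\]
Since $\|v\|_\infty\le1/\|e_1\|\le\sqrt n/\log^2n$, the last term is $O(\sqrt{n/\log n})=o(\sqrt\lambda)$.

\smallskip
\noindent\textbf{Case (M).} We may replace $G$ by $OGO'$, where $O$ and $O'$ are independent Haar matrices. Applying (F5) to $O$ gives
\[
\E|\ip{v}{G}|\le\big(\sqrt{2/\pi}+o(1)\big)\,\E|GO'v^{\sf T}|/\sqrt d .
\]
Moreover, $\E|GO'v^{\sf T}|^2=|v|^2\,\E|G|^2/d\le8\lambda d$.

\smallskip
This proves \eqref{eq:clt} in all three cases. Dividing it by $2$ gives \eqref{eq:goal}.\hfill$\blacksquare$

\section{Proofs for the Spaces $\ell_p^n$}\label{app:lp}

\subsection{Proof of Corollary~\ref{cor:lp}}

We use the norm $n^{-1/p}\|x\|_p$ and show that $\lambda/n\to\mu_p$. For $p=\infty$, the cube $[-1,1]^n$ has $\lambda=\pi^2n/4$.

Let $p<\infty$. Take $\psi\in C_c^1(\R)$ with $\int\psi^2=1$, and put $m=\int|x|^p\psi^2$. Scaling and convexity give
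\[
\int(\psi')^2\ge\mu_pm^{-2/p}\ge\mu_p\int\Big(1+\frac2p-\frac2p|x|^p\Big)\psi^2 .
\]
The inequality between the two outer terms is homogeneous, so it holds for every $\psi\in C_c^1(\R)$. Apply it along each coordinate of a test function supported in $B$, and sum over the coordinates. Since $\sum_i|x_i|^p\le n$ on $B$, we get $\lambda\ge n\mu_p$.

Conversely, choose a normalized $\psi$ with $m<1$ and $\int(\psi')^2\le\mu_p+\varepsilon$, and fix $r\in(m^{1/p},1)$. Consider the test function
\[
\zeta(x)\prod_i\psi(x_i),\qquad\zeta(x)=\min\Big\{1,\frac{(1-\|x\|)_+}{1-r}\Big\}.
\]
Its $L^2$ norm tends to $1$ by the law of large numbers. The $L^2$ norm of its gradient is at most $\sqrt{n(\mu_p+\varepsilon)}+1/(1-r)$. Hence $\limsup\lambda/n\le\mu_p+\varepsilon$. The corollary now follows from Theorem~\ref{thm:main}.\hfill$\blacksquare$

\subsection{Proof of Proposition~\ref{prop:small}}

\noindent\textbf{Lower bound.} Let $E$ be a set of positive volume and finite perimeter whose $\ell_p$ diameter is at most $1$. Put
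\[
\beta_i=\frac{|\partial_i1_E|(\R^n)}{2\vol(E)},\qquad\bar\beta=\frac1n\sum_i\beta_i .
\]
We apply Proposition~\ref{prop:reduction} with $D=1$ and $\xi$ uniform on $\{e_1,\dots,e_n\}$. Each cluster $E$ contributes $\bar\beta\vol(E)$ to the cost, so it suffices to show that $\bar\beta^{\,p}\ge n/(p+1)$.

Let $X$ be uniform on $E$. Let $M_i$ be the essential supremum of the conditional density of $X_i$ given $X_1,\dots,X_{i-1}$. On a line that meets $E$ in positive length, $1_E$ has variation at least $2$. Therefore
\[
\E M_i\le\frac1{\vol(E)}\int\operatorname*{ess\,sup}_{x_i}1_E(x)\prod_{j\ne i}dx_j\le\beta_i .
\]
Generate $X$ from independent uniform variables $u_1,\dots,u_n$ on $[0,1]$ by successive conditional quantiles, that is, by the Knothe--Rosenblatt map. Generate $X'$ in the same way from $1-u_1,\dots,1-u_n$, and define $M_i'$ accordingly. Given $u_1,\dots,u_{i-1}$, the difference $X_i-X_i'$ increases in $u_i$ at rate at least $1/M_i+1/M_i'$. Since $\min_z\int_0^1|u-z|^p\,du=2^{-p}/(p+1)$, Jensen's inequality gives
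\[
\E|X_i-X_i'|^p\ge\frac{2^{-p}}{p+1}\,\E\Big(\frac1{M_i}+\frac1{M_i'}\Big)^p\ge\frac{\beta_i^{-p}}{p+1}.
\]
Both points lie in $E$ almost surely. Hence $p+1\ge\sum_i\beta_i^{-p}\ge n\bar\beta^{\,-p}$, as required.

\medskip
\noindent\textbf{Upper bound for $1\le p<2$.} Fix $\varepsilon>0$ and put $r=(n\,\E|Z_1|^p)^{1/p}$. Use the clock partition with kernel proportional to $\phi\chi$, where $\chi$ decreases linearly from $1$ to $0$ as $\|x\|_p$ goes from $(1+\varepsilon)r$ to $(1+2\varepsilon)r$. By the law of large numbers, $\int\phi\chi\to1$. Also $\Gamma_\phi(v)=|v|/\sqrt\pi\le\|v\|_p/\sqrt\pi$. By \eqref{eq:cut}, the partition has rate $1/\sqrt\pi+o(1)$. It is $2(1+2\varepsilon)r$-bounded, and we let $\varepsilon\to0$.

\medskip
\noindent\textbf{Sharper upper bound for $p=1$.} Let $n$ be large, and put $\eta=\sqrt{(\log n)/n}$ and $h=(2-8\eta)/n$. Sample independently a uniformly shifted coarse grid of side $h$, a uniformly shifted fine grid of side $1/n$, and a radius $\rho$ uniform on $[\frac12-\eta,\frac12]$. Let $c(x)$ be the center of the coarse cube containing $x$, and call $x$ \emph{inner} if $\|x-c(x)\|_1\le\rho$. Group the inner points by coarse cubes and the remaining points by fine cubes. This partition is $1$-bounded.

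The variable $\|x-c(x)\|_1$ is a sum of $n$ independent terms in $[0,1/n]$, and its mean is $\frac12-2\eta$. By Hoeffding's inequality, $x$ fails to be inner with probability at most $e^{-2n\eta^2}=n^{-2}$.

If $x$ and $y$ are separated, one of three events occurs. Either the coarse grid separates them, or they share a coarse cube and exactly one of them is inner, or $x$ is not inner and the fine grid separates them. The rate is therefore at most
\[
\frac1h+\frac1\eta+n^{-2}\cdot n=\frac n2+O\big(\sqrt{n\log n}\big).
\]
This completes the proof.\hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem[Alon and Klartag(2009)]{AlonKlartag2009}
N.~Alon and B.~Klartag. Economical toric spines via Cheeger's inequality. \emph{Journal of Topology and Analysis}, 1:101--111, 2009.

\bibitem[Ambrosio et~al.(2000)]{AFP2000}
L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

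\bibitem[Bartal(1996)]{Bartal1996}
Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem[Borell(1975)]{Borell1975}
C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Inventiones Mathematicae}, 30:207--216, 1975.

\bibitem[Brascamp and Lieb(1976)]{BrascampLieb1976}
H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{Journal of Functional Analysis}, 22:366--389, 1976.

\bibitem[Buchbinder et~al.(2013)]{BNS2013}
N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential clocks and the multiway cut problem. In \emph{STOC}, 2013.

\bibitem[C\u{a}linescu et~al.(2005)]{CKR2005}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM Journal on Computing}, 34:358--372, 2005.

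\bibitem[Charikar et~al.(1998)]{Charikar1998}
M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin. Approximating a finite metric by a small number of tree metrics. In \emph{FOCS}, 1998.

\bibitem[Goldstein(2010)]{Goldstein2010}
L.~Goldstein. Bounds on the constant in the mean central limit theorem. \emph{Annals of Probability}, 38:1672--1689, 2010.

\bibitem[Gross(1975)]{Gross1975}
L.~Gross. Logarithmic Sobolev inequalities. \emph{American Journal of Mathematics}, 97:1061--1083, 1975.

\bibitem[Kindler et~al.(2008)]{KORW2008}
G.~Kindler, R.~O'Donnell, A.~Rao, and A.~Wigderson. Spherical cubes and rounding in high dimensions. In \emph{FOCS}, 2008.

\bibitem[Lawlor and Morgan(1994)]{LawlorMorgan1994}
G.~Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific Journal of Mathematics}, 166:55--83, 1994.

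\bibitem[Meckes(2008)]{Meckes2008}
E.~Meckes. Linear functions on the classical matrix groups. \emph{Transactions of the American Mathematical Society}, 360:5355--5366, 2008.

\bibitem[Miller et~al.(2013)]{MPX2013}
G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem[Milman and Neeman(2022)]{MilmanNeeman2022}
E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Annals of Mathematics}, 195:89--206, 2022.

\bibitem[Moulton and Jiang(2018)]{MoultonJiang2018}
R.~Moulton and Y.~Jiang. Maximally consistent sampling and the Jaccard index of probability distributions. In \emph{ICDM}, 2018.

\bibitem[Naor(2024)]{Naor2024}
A.~Naor. \emph{Extension, Separation and Isomorphic Reverse Isoperimetry}. Memoirs of the European Mathematical Society, 2024.

\bibitem[Novaga and Song(2026)]{NovagaSong2026}
M.~Novaga and L.~Song. Asymptotic isoperimetry for parallelohedra. arXiv:2611.34898, 2026.

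\end{thebibliography}

\end{document}
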